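\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\rr}{\bar r}
\newcommand{\kr}{\bar\kappa}
\newcommand{\C}{\mathbb C}
\newcommand{\Ex}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cW}{\mathcal W}
\newcommand{\bs}{\backslash}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{The Optimal Hanna Neumann Inequality for Groups Acting on Trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the Strengthened Hanna Neumann Conjecture, proved for free groups by Friedman and by Mineyev, to every countable group acting on a tree with finite edge stabilizers. The vertex stabilizers are arbitrary, and the constant is optimal for each action. This proves the conjecture of Dicks and Ivanov on free products and its analogue for Kurosh rank. It also gives the optimal constant for each virtually free group.

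We further sharpen the inequality in terms of the join of the two subgroups. For free groups this proves Soroko's conjecture on the ranks that an intersection and a join can have together.

The proof uses an $\ell^2$ version of Friedman's power kernels, with random coefficients. We show that such a kernel determines a family of subtrees, and that this family is not random.
\end{abstract}
\maketitle

\section{Introduction}

Write $\rr(H)=\max(0,\rank(H)-1)$ for the reduced rank of a free group. Hanna Neumann \cite{Ne56} proved that finitely generated subgroups $H,K$ of a free group $G$ satisfy $\rr(H\cap K)\le 2\,\rr(H)\rr(K)$, and conjectured that the $2$ is unnecessary. Walter Neumann \cite{Ne90} proposed the stronger inequality
\begin{equation}\label{eq:shnc}
\sum_{KgH\in K\bs G/H}\rr(K\cap gHg^{-1})\le \rr(H)\,\rr(K),
\end{equation}
the Strengthened Hanna Neumann Conjecture (or SHNC). It was proved by Friedman \cite{Fr15} and, independently, by Mineyev \cite{Mi12}.

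This paper improves equation~\eqref{eq:shnc} in two ways. The first is to drop the assumption that $G$ is free. An action of $G$ on a tree with finite edge stabilizers gives an Euler characteristic, $\chi(H)$, to each \emph{tame} subgroup, and in particular to each finitely generated one (Definition~\ref{de:tame}). Put $\rho(H)=\max(0,-\chi(H))$; this is $\rr(H)$ if $H$ acts freely. Let $\delta$ be the infimum of the positive values of $\rho$ on tame subgroups of $G$.

\begin{theorem}\label{th:optimal}
Let a countable group $G$ act on a tree, without inversions and with finite edge stabilizers. Then any tame subgroups $H,K$ satisfy
$$
\delta\sum_{KgH\in K\bs G/H}\rho(K\cap gHg^{-1})\le\rho(H)\,\rho(K).
$$
If the two sides are equal and nonzero, then $K$ and some conjugate of $H$ lie in a tame subgroup $J$ with $\rho(J)=\delta$.
\end{theorem}

Taking $H=K$ shows that no larger number can replace $\delta$. For a free action of a nonabelian group, $\delta=1$ and we recover the SHNC. For free products we obtain the conjecture of Dicks and Ivanov \cite{DI08}. To our knowledge, that conjecture was open even for $C_5*C_5$, and for general torsion-free factors.

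The second improvement takes into account the subgroup that $H$ and $K$ generate (Theorem~\ref{th:main}). For free groups it proves a conjecture of Soroko \cite{So19} and answers a question of Ivanov.

Let us describe the method. Friedman maps the translates of the graph of $H$ to a constant sheaf of rank $m$ by a generic matrix, and calls the kernel an $m$-th power kernel. He finishes by showing that its maximum excess is divisible by the order of a finite Galois group. Torsion destroys this divisibility, and our groups need not have any finite quotients. We therefore work on the tree itself, with square-summable flows, as Mineyev does, and with a random matrix.

In place of divisibility we prove a structure theorem. The flows that occur in a power kernel span a space $Z$. The functions of finite energy that annihilate $Z$ behave like an algebra, and the characters of this algebra single out subtrees whose flows span $Z$. A short analytic argument then shows that $Z$ is not random. So the subtrees come from subgroups, and $\dim Z\ge\delta$ unless $Z=0$.

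The closest precedent for the structure theorem is Jaikin-Zapirain's $L^2$-subgroup rigidity of free groups \cite{JZ24}, whose proof is quite different. Kernels with vanishing first Betti number also underlie \cite{JZ17} and the extensions of the SHNC in \cite{AJ22,FM23}. Those extensions concern pro-$p$ groups, surface groups and certain graphs of free groups. Our proof of Theorem~\ref{th:main} uses no ordering of the group, no residual finiteness, and no case of the Atiyah conjecture.

The paper is laid out as follows. Section~\ref{se:main} states the results and compares them with earlier work. Section~\ref{se:dim} collects facts on von Neumann dimension, and Section~\ref{se:kernel} defines power kernels. Section~\ref{se:span} proves the structure theorem, and Section~\ref{se:vary} studies how a power kernel varies with its matrix. Section~\ref{se:proof} deduces the main results. Section~\ref{se:end} gives a second proof for free groups.

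\section{Basic Definitions and Main Results}\label{se:main}

In this section we define $\rho$, state the main theorem, and describe three special cases.

\subsection{Tame Subgroups and the Main Theorem}

Throughout, $G$ is a countable group acting on a directed tree $T$ with finite edge stabilizers. The tree has vertex set $V$ and edge set $E$, and an edge $e$ has tail $te$ and head $he$. Passing to an invariant subtree, we may take $T$ to be countable. We set $1/\infty=0$.

\begin{definition}\label{de:tame}
A subgroup $H\le G$ is \emph{tame} if it preserves a subtree $L$ that has finitely many $H$-orbits of edges. We call such an $L$ \emph{cofinite} for $H$, and we set
$$
\chi(H)=\sum_{v\in H\bs V_L}\frac1{|H_v|}-\sum_{e\in H\bs E_L}\frac1{|H_e|},\qquad \rho(H)=\max(0,-\chi(H)).
$$
\end{definition}

This does not depend on $L$. Any two choices lie in a third, and when $L$ is enlarged, each new vertex has the same stabilizer as its first edge towards $L$. We assume that $\rho$ takes some positive value, since otherwise there is nothing to prove.

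\begin{theorem}\label{th:main}
Let $H,K\le G$ be tame. Let $g_1=1,g_2,\dots,g_r$ lie in distinct double cosets $KgH$, with each $K\cap g_iHg_i^{-1}$ infinite. Put
$$
J=\langle H,K,g_2,\dots,g_r\rangle,\qquad c=\sum_{i=1}^r\rho(K\cap g_iHg_i^{-1}),
$$
and assume $c>0$. Then $J$ is tame, and $\delta c\le ab$ for some real numbers $a,b$ with
$$
0\le a\le\rho(H),\qquad 0\le b\le\rho(K),\qquad a+b\le\rho(H)+\rho(K)-\rho(J)+\delta .
$$
\end{theorem}

\subsection{Free Products}

Let $G$ be the free product of a free group and arbitrary groups $G_i$. Let $q$ be the least order, other than $1$ or $2$, of a finite subgroup of $G$. Put $\theta=q/(q-2)$, with $q=\infty$ and $\theta=1$ if there is no such subgroup. Put $\beta=2$ if $G$ has an element of order two, and $\beta=1$ otherwise.

The Kurosh decomposition of $H\le G$ has a free part, of rank $r$ say, and $k$ nontrivial factors that are conjugate into the $G_i$. The \emph{reduced Kurosh rank} is $\kr(H)=\max(0,r+k-1)$. If $k=0$ we call $H$ \emph{factor-free}, and then $\kr(H)=\rr(H)$.

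\begin{corollary}\label{cr:DI}
Countable subgroups $H,K\le G$ of finite Kurosh rank satisfy
$$
\sum_{KgH}\kr(K\cap gHg^{-1})\le\beta\theta\;\kr(H)\,\kr(K).
$$
In particular, if $G$ has no element of order two, then finitely generated factor-free subgroups satisfy $\sum\rr(K\cap gHg^{-1})\le\theta\,\rr(H)\rr(K)$.
\end{corollary}

The last assertion is the Dicks--Ivanov conjecture, in its strengthened form. Dicks and Ivanov \cite{DI08} proved the bound $2\theta$ for factor-free subgroups, and showed that nothing below $\beta\theta$ is possible. Ivanov \cite{Iv08} extended the bound $2\theta$ to Kurosh rank. The conjecture was known for $C_3*C_3$ \cite{DI10} and for left-orderable factors \cite{AMS14,Iv17}; see \cite{Iv16} for a discussion.

\subsection{Virtually Free Groups}

A finitely generated virtually free group acts on a tree with finite stabilizers. Its tame subgroups are the finitely generated ones, and $\rho(H)=\rr(H_0)/[H:H_0]$ for any free $H_0$ of finite index in $H$. Theorem~\ref{th:optimal} says that the best constant for $G$ is $1/\delta$.

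Klyachko and Zakharov \cite{KZ21}, extending \cite{KP20}, obtained the constant $[G:F]$ for any free subgroup $F$ of finite index. One always has $1/\delta\le[G:F]$. For $C_5*C_7$ their constant is at least $35$, that of \cite{DI08} is $10/3$, and ours is $5/3$.

\subsection{Joins in Free Groups}

\begin{corollary}\label{cr:Soroko}
Let $H,K$ be finitely generated subgroups of a free group, with $1\le\rr(H)\le\rr(K)$. Put $i=\rank(H)+\rank(K)-\rank\langle H,K\rangle$. Then
$$
\rr(H\cap K)\le
\begin{cases}\lfloor i^2/4\rfloor&\text{if } i\le2\,\rr(H),\\
\rr(H)\,\bigl(i-\rr(H)\bigr)&\text{if } i\ge2\,\rr(H).\end{cases}
$$
In particular, $\rr(H\cap K)=\rr(H)\rr(K)$ forces $\langle H,K\rangle$ to have rank two.
\end{corollary}

Soroko \cite[Theorem~1.1]{So19} realized every value that this bound allows, apart from the excluded case $i=0$, $H\cap K\ne1$. He conjectured that no other values occur, and proved this when $H$ has rank two. The last sentence of the corollary answers a question of Ivanov recorded in \cite{So19}. The earlier general bounds in terms of the join are Kent's \cite{Ke09} and Ivanov's bound $i(i-1)/2$ \cite{Iv18}.

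\section{Stationary Subspaces and Their Dimension}\label{se:dim}

In this section we recall von Neumann dimension, in a form that allows randomness, and prove three lemmas. See \cite{Lu02} for background.

Let $G$ act on a standard probability space, preserving the measure. Let $I$ be a countable $G$-set with finite stabilizers. A random closed subspace $U\subset\ell^2(I)$, or a random operator, is \emph{stationary} if it is measurable and equivariant. ``Bounded'' means bounded by a non-random constant, and we often omit ``almost surely.'' With $P_U$ the orthogonal projection, set
$$
\dim_GU=\sum_{i\in G\bs I}\frac{\Ex\|P_U\one_i\|^2}{|G_i|}.
$$
We use the same definition for subgroups of $G$. The \emph{rank} of an operator is the dimension of the closure of its image.

The \emph{mass transport principle} says that a diagonally invariant function $F\colon I\times I'\to[0,\infty]$ satisfies
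$$
\sum_{i\in G\bs I}\frac1{|G_i|}\sum_{i'\in I'}F(i,i')=\sum_{i'\in G\bs I'}\frac1{|G_{i'}|}\sum_{i\in I}F(i,i').
$$
We use the following standard facts freely.
\begin{enumerate}
\item Dimension is additive, is continuous along increasing unions, and vanishes only on the zero subspace.
\item A closed, densely defined, stationary operator $A$ has rank $\dim_G(\ker A)^\perp$. This follows from polar decomposition and mass transport.
\item Rank is lower semicontinuous under uniform norm convergence $A_k\to A$. Indeed, for large $k$, $A_k$ is injective on the spectral subspace where $|A|\ge\epsilon$.
\item A non-random equivariant family $(U_\ell)$, indexed by a $G$-set $\cL$, has $\dim_G\bigoplus_\ell U_\ell=\sum_{\ell\in G\bs\cL}\dim_{G_\ell}U_\ell$.
\end{enumerate}

\begin{lemma}\label{lm:pencil}
Let $A,B\colon U\to U'$ be bounded and stationary, with $\dim_GU<\infty$. Then $r(\tau)=\rank(A+\tau B)$ is constant outside a countable subset of $\C$.
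\end{lemma}
\begin{proof}
Let $X$ be an indeterminate. Let $R_k$ be the rank of $A+XB$ on the polynomials of degree less than $k-1$ with coefficients in $U$. Evaluation at distinct points $\tau_1,\dots,\tau_k$ identifies this map with the restriction of $\bigoplus_j(A+\tau_jB)$ to a subspace of codimension $\dim_GU$. Hence
$$R_k\le r(\tau_1)+\dots+r(\tau_k)\le R_k+\dim_GU.$$
Letting $k\to\infty$, we see that for $\alpha<\alpha'$ the sets $\{r\le\alpha\}$ and $\{r\ge\alpha'\}$ cannot both be infinite. As $r$ is bounded, there is an $r_0$ such that $\{|r-r_0|>\epsilon\}$ is finite for each $\epsilon>0$.
\end{proof}

In the next two lemmas we assume that $G\bs E$ is finite.

\begin{lemma}\label{lm:domain}
Let $U\subset\ell^2(I)$ be stationary. Let $(\Lambda_e)_{e\in E}$ be a stationary family of continuous linear maps from $U$ to Hilbert spaces of dimension at most $M$. Then the $u$ with $\sum_e\|\Lambda_eu\|^2<\infty$ are dense in $U$.
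\end{lemma}
\begin{proof}
First suppose that always $\|\Lambda_e\|\le R$. Then $\sum_i\|\Lambda_eP_U\one_i\|^2\le MR^2$. By mass transport, $\sum_e\|\Lambda_eP_U\one_i\|^2$ has finite expectation. The vectors $P_U\one_i$ span a dense subspace of $U$.

In general, let $Q_e=(\ker\Lambda_e)^\perp\subset U$ if $\|\Lambda_e\|>R$, and $Q_e=0$ otherwise. By the first case, the closed operator $u\mapsto(P_{Q_e}u)_e$ is densely defined. So its kernel, $U_R$, has codimension at most
$$\dim_G\bigoplus_eQ_e\le M\sum_{e\in G\bs E}\mathbb P(\|\Lambda_e\|>R).$$
This tends to $0$ as $R\to\infty$, and the first case applies on each $U_R$.
\end{proof}

Fix a vertex $o$, and let $|e|$ be the distance from $o$ to the farther end of $e$. Suppose that $I$ has an equivariant map $p\colon I\to E$. Call $z\in\ell^2(I)$ \emph{tempered} if $\sum_i|p(i)|\,|z(i)|^2<\infty$. Let $C_e$ be multiplication by the indicator of those $i$ for which $p(i)\ne e$ and $p(i)$ lies on the head side of $e$.

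The next lemma uses finite-rank commutators on a tree, an idea of Connes that Linnell applied in \cite{Li93}.

\begin{lemma}\label{lm:tempered}
Let $U\subset\ell^2(I)$ be stationary. Suppose that for each $e$, some closed subspace of $U$ of complex codimension at most $M$ is mapped into $U$ by $C_e$. Then tempered vectors are dense in $U$.
\end{lemma}
\begin{proof}
Let $P=P_U$. The operator $(1-P)C_eP$ has norm at most $1$, and its image has complex dimension at most $M$. Hence $C_eP-PC_e$ has squared Hilbert--Schmidt norm at most $2M$. That is,
$$\sum_{i,j}|P(i,j)|^2\,|C_e(i)-C_e(j)|\le2M.$$
By mass transport, for each $i$ the sum of the same terms over $e$ and $j$ has finite expectation. Every edge $e$ strictly between $p(i)$ and $p(j)$ has $C_e(i)\ne C_e(j)$. So each $P\one_i$ is tempered.
\end{proof}

\section{Flows and Power Kernels}\label{se:kernel}

In this section we express $\rho$ as a dimension, explain how to multiply a flow by a function, and define power kernels.

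\subsection{Flows on Marked Subtrees}\label{sb:flows}

Write $\dv z(v)=\sum_{he=v}z(e)-\sum_{te=v}z(e)$.

\begin{definition}
A \emph{marked subtree} is a subtree $L$ with a set of marked vertices that includes all vertices of infinite degree in $L$. Its space of \emph{flows}, $W(L)\subset\ell^2(E)$, consists of the $z$ supported on $L$ with $\dv z=0$ at all unmarked vertices of $L$. The \emph{standard marking} marks only the vertices of infinite degree.
\end{definition}

If $L$ is cofinite for $H$ and has an edge, then $v$ has infinite degree in $L$ iff $H_v$ is infinite.

\begin{lemma}\label{lm:euler}
Let $L$ be cofinite for $H$, with at least one edge and an $H$-invariant marking. If $L$ is finite and has no marks, then $W(L)=0$. Otherwise
$$
\dim_HW(L)=-\chi(H)+\sum_{\text{marked }v\in H\bs V_L}\frac1{|H_v|}.
$$
In all cases $\dim_HW(L)\ge\rho(H)$, with equality for the standard marking.
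\end{lemma}
\begin{proof}
The space $W(L)$ is the kernel of the bounded operator $\dv$ from $\ell^2(E_L)$ to $\ell^2$ of the unmarked vertices. An element of the kernel of its adjoint, extended by zero to the marks, is constant on $L$. So that kernel vanishes unless $L$ is finite and has no marks. In that exceptional case $H$ is finite and $\rho(H)=0$.
\end{proof}

Let $L,Y$ be marked subtrees, cofinite for $H,K$ respectively. Mark a vertex of $Y\cap gL$ if it is marked in both. Then
$$W(Y\cap gL)\subset W(Y)\cap gW(L).$$
Each edge lies in $gL$ for boundedly many cosets $gH$, since edge stabilizers are finite. Hence the pairs $(e,gH)$ with $e\in Y\cap gL$ form finitely many $K$-orbits. So $Y\cap gL$ has an edge for only finitely many double cosets, and whenever it is nonempty it is cofinite for $K\cap gHg^{-1}$.

If $Y\cap gL$ is empty, then $K\cap gHg^{-1}$ fixes the path from $Y$ to $gL$ and is finite. Thus $K\cap gHg^{-1}$ is always tame, and its $\rho$ is at most $\dim_{K\cap gHg^{-1}}W(Y\cap gL)$.

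\subsection{Functions of Finite Energy}

For $f\colon V\to\C$ put $df(e)=f(he)-f(te)$. Let $\cD$ be the Hilbert space of $f$ with $df\in\ell^2(E)$, with squared norm $|f(o)|^2+\|df\|^2$. We use the bilinear pairing
$$\langle z,f\rangle=\sum_ez(e)\,df(e),$$
also for $z$ with values in a Hilbert space. Let $\gamma_e$ be the indicator of the vertices on the head side of $e$. Then
\begin{equation}\label{eq:cut}
\langle z,\gamma_e\rangle=z(e),\qquad d(f\gamma_e)=f(he)\one_e+C_e\,df.
\end{equation}

Call $f$ tempered if $df$ is. Since $|f(v)-f(o)|^2\le\mathrm{dist}(o,v)\|df\|^2$, a product of two tempered functions lies in $\cD$.

We also record summation by parts. Let $w\in W(X)$, and let $u$ vanish at the marks of $X$. Then
\begin{equation}\label{eq:parts}
\sum_{e\in E_X}\bigl(|u(te)|^2+|u(he)|^2\bigr)<\infty\quad\Longrightarrow\quad\langle w,u\rangle=0.
\end{equation}

\begin{lemma}\label{lm:mult}
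Let $z$ be tempered, and let $f\in\cD$ satisfy $\langle z,f\rangle=0$. Define
$$(fz)(e)=\langle z,f\gamma_e\rangle.$$
Then $fz$ is square-summable. For all $f'\in\cD$ we have $\langle fz,f'\rangle=\langle z,ff'\rangle$, the last series converging absolutely.
\end{lemma}
\begin{proof}
Reversing an edge $e$ negates $z(e)$ and replaces $\gamma_e$ by $1-\gamma_e$, so it negates $(fz)(e)$. Hence we may direct all edges away from $o$. Write $e'>e$ if $e'$ lies beyond $e$. Then
$$
(fz)(e)=f(he)z(e)+\sum_{e'>e}df(e')z(e').
$$
The first term is square-summable because $f(he)=O(|e|^{1/2})$. The second has squared norm at most $\|df\|^2\sum_{e'>e}\|z(e')\|^2$. The sum of these bounds over $e$ is at most $\|df\|^2\sum_{e'}|e'|\,\|z(e')\|^2$, which is finite.

Since $\sum_{e<e'}|df'(e)|\le|e'|^{1/2}\|df'\|$, we may interchange sums to get
\begin{align*}
\langle fz,f'\rangle&=\sum_ez(e)\Bigl(f(he)\,df'(e)+\bigl(f'(te)-f'(o)\bigr)df(e)\Bigr)\\
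&=\langle z,ff'\rangle-f'(o)\langle z,f\rangle.\qedhere
\end{align*}
\end{proof}

\subsection{Definition of Power Kernels}

From here to the end of Section~\ref{se:vary}, assume that $G\bs E$ is finite. Fix a marked subtree $L$, cofinite for $H$ and with $H$-invariant marking. Fix also integers $m,n\ge1$.

Let $\cL=G/H\times\{1,\dots,n\}$, and put $L_\ell=gL$ for $\ell=(gH,j)$. Let $M$ bound the size of the sets $\cL_e=\{\ell: e\in L_\ell\}$. Put
$$\cW=\bigoplus_{\ell\in\cL}W(L_\ell).$$
We view $z=(z_\ell)\in\cW$ as a function on $E$ with $z(e)\in\C^{\cL_e}\subset\ell^2(\cL)$.

\begin{definition}
Let $x=(x_\ell)_{\ell\in\cL}$ be a bounded stationary family of vectors in $\C^m$. Define
$$\Phi_x\colon\cW\to\ell^2(E)^m,\qquad(\Phi_xz)(e)=\sum_\ell z_\ell(e)\,x_\ell .$$
The \emph{power kernel} of $x$ is $N(x)=\ker\Phi_x$. Its \emph{span}, $Z(x)\subset\ell^2(E)$, is the closed span of all components $z_\ell$ of all $z\in N(x)$.
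\end{definition}

Thus $N(x)$ is an $\ell^2$ analogue of the first homology group of an $m$-th power kernel in the sense of \cite{Fr15}.

\section{The Span of a Power Kernel}\label{se:span}

In this section we prove the structure theorem.

\begin{theorem}\label{th:structure}
Almost surely, $Z=Z(x)$ determines an indexed family of marked subtrees $X$, by an equivariant rule depending only on $Z$, with the following properties.
\begin{enumerate}
\item Each edge lies in at most $M$ members.
\item The sum map $\bigoplus_XW(X)\to\ell^2(E)$ is injective, and its image is a dense subspace of $Z$.
\item Each vertex is marked in at most one member. If it is marked in one, then it has infinite degree in $T$ or is marked in some $L_\ell$.
\end{enumerate}
\end{theorem}

Write $N=N(x)$, and let
$$\cA=\{f\in\cD:\langle w,f\rangle=0\text{ for all }w\in Z\}.$$
This space contains the constants, and its annihilator is $Z$. The constructions below use only orthogonal projections and finite-dimensional linear algebra, so they are measurable.

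\subsection{An Algebra at Each Edge}

If $z\in N$ and $z(e)=0$, then $C_ez\in N$. So tempered vectors are dense in $N$, by Lemma~\ref{lm:tempered}.

\begin{lemma}\label{lm:acts}
If $z\in N$ is tempered and $f\in\cA$, then $fz\in N$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lm:mult}, $fz$ is square-summable. If $e\notin L_\ell$, then $\gamma_e$ is constant on $L_\ell$, so $(fz_\ell)(e)=0$.

Let $v$ be an unmarked vertex of $L_\ell$, and direct the edges $e_1,\dots,e_k$ of $L_\ell$ at $v$ away from $v$. On $L_\ell$ we have $\sum_if\gamma_{e_i}=f-f(v)+f(v)\sum_i\gamma_{e_i}$. Hence
$$\sum_i(fz_\ell)(e_i)=\langle z_\ell,f\rangle+f(v)\sum_iz_\ell(e_i)=0.$$
Finally, $\Phi_x(fz)(e)=\langle\Phi_xz,f\gamma_e\rangle=0$.
\end{proof}

Let $N_e=\{z(e):z\in N\}$, a space of complex dimension at most $M$. For $f\in\cA$ define an operator $A_e(f)$ on $N_e$ by
$$A_e(f)\,z(e)=\langle z,f\gamma_e\rangle\qquad(z\in N).$$
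This is well defined: if $z(e)=0$, the right side is $\langle C_ez,f\rangle=0$ by equation~\eqref{eq:cut}. It takes values in $N_e$ by Lemma~\ref{lm:acts}, since each element of $N_e$ is the value of a tempered $z$.

The map $A_e$ is linear and continuous, sends $1$ to the identity, and does not depend on the direction of $e$. Its kernel is
$$I_e=\{f\in\cA:f\gamma_e\in\cA\}.$$
If $f\in I_e$ and $f(he)=0$, then $C_e\,df=d(f\gamma_e)\in d\cA$. So Lemma~\ref{lm:tempered} applies to $d\cA$, and tempered functions are dense in $\cA$.

Let $f,f'\in\cA$ and $z\in N$ all be tempered. By Lemmas~\ref{lm:mult} and~\ref{lm:acts},
$$
\langle z,ff'\rangle=\langle fz,f'\rangle=0,\qquad
A_e(f')A_e(f)z(e)=\langle fz,f'\gamma_e\rangle=\langle z,ff'\gamma_e\rangle .
$$
Thus $ff'\in\cA$ and $A_e(f')A_e(f)=A_e(ff')$. So $A_e(\cA)\cong\cA/I_e$ is a finite-dimensional commutative algebra, whose product is induced by that of tempered functions.

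Let $\Sigma_e$ be the set of its characters, viewed as continuous linear functionals on $\cA$. This set depends only on $Z$, is linearly independent, and has at most $M$ elements. For $\omega\in\Sigma_e$, let $\pi_{e,\omega}$ be the projection of $N_e$ onto the joint generalized eigenspace of $\omega$. These projections sum to the identity. For $\omega\notin\Sigma_e$ put $\pi_{e,\omega}=0$.

\subsection{The Subtrees}

Let $T_\omega$ be the subgraph formed by the edges $e$ with $\omega\in\Sigma_e$. Mark a vertex $v$ of $T_\omega$ if $\omega(f)=f(v)$ for all $f\in\cA$. The family in Theorem~\ref{th:structure} consists of the components of all the $T_\omega$. Let $W(T_\omega)$ be the direct sum of the spaces of flows of the components of $T_\omega$.

Property (1) and the first sentence of (3) are clear. Suppose that $v$ has finite degree in $T$ and is marked in no $L_\ell$. Then $\one_v\in\cA$, and $\one_v\in I_e$ for all $e$. So every $\omega$ vanishes on $\one_v$, and $v$ is never marked. This proves (3).

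Call $f\in\cA$ \emph{regular} if
$$\sum_e\|A_e(f)-f(te)\|^2<\infty.$$
Using $he$ in place of $te$ gives the same condition. The summand depends only on $df$, so by Lemma~\ref{lm:domain} the regular functions form a dense subspace of $\cA$. It contains the constants.

If $e\in T_\omega$, then $\omega(f)$ is an eigenvalue of $A_e(f)$. Hence for regular $f$ the function $u=f-\omega(f)$ satisfies
$$\sum_{e\in T_\omega}\bigl(|u(te)|^2+|u(he)|^2\bigr)<\infty.$$
In particular, $u$ vanishes at each vertex of infinite degree in $T_\omega$. By density such vertices are marked, so the components of $T_\omega$ are indeed marked subtrees.

Apply equation~\eqref{eq:parts} to $u$ and to $u\gamma_e$. For $w\in W(T_\omega)$ we get
\begin{equation}\label{eq:eigen}
\langle w,f\rangle=0,\qquad\langle w,f\gamma_e\rangle=\omega(f)\,w(e),
\end{equation}
first for regular $f$ and then, by continuity, for all $f\in\cA$.

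The first equation gives $W(T_\omega)\subset Z$. If $\sum_\omega w_\omega=0$ with $w_\omega\in W(T_\omega)$, the second gives $\sum_{\omega\in\Sigma_e}w_\omega(e)\,\omega=0$. So every $w_\omega(e)$ is zero. This proves injectivity in (2).

\subsection{Splitting a Flow}

It remains to show that the image in (2) is dense. By Lemma~\ref{lm:domain}, the $z\in N$ with $\sum_{e,\omega}\|\pi_{e,\omega}z(e)\|^2<\infty$ are dense in $N$. For such a $z$ put $z^\omega(e)=\pi_{e,\omega}z(e)$, so that $z=\sum_\omega z^\omega$. It suffices to show that $\dv z^\omega(v)=0$ at each unmarked vertex $v$ of $T_\omega$. For then $z^\omega_\ell\in W(T_\omega)$, and $z_\ell$ lies in the image.

Let $E_v$ be the set of edges of $T$ at $v$, all directed away from $v$. This set may be infinite.

We first choose a regular $f$ with $f(v)=0$ and $\omega(f)\ne0$, such that $\omega'(f)\ne\omega(f)$ for all other $\omega'\in\bigcup_{e\in E_v}\Sigma_e$. As $v$ is unmarked, there is a regular $f_0$ with $f_0(v)=0$ and $\omega(f_0)=1$. By regularity, only finitely many of these $\omega'$ have $|\omega'(f_0)|>1/2$. Choose a regular $f_1$ with $f_1(v)=0$ that separates $\omega$ from each of them. The values $\omega'(f_1)$ are bounded, so $f=f_0+\epsilon f_1$ works for a suitable small $\epsilon$.

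The operator $A=\bigoplus_{e\in E_v}A_e(f)$ on $\bigoplus_{e\in E_v}N_e$ is compact, because $f$ is regular and $f(v)=0$. Let $N_v$ be the closure of the set of restrictions to $E_v$ of elements of $N$. It has two properties.
\begin{enumerate}
\item[(a)] $AN_v\subset N_v$. This follows from Lemma~\ref{lm:acts} and the density of tempered vectors.
\item[(b)] $\sum_{e\in E_v}A_e(f)y(e)=0$ for all $y\in N_v$. Indeed, $f=\sum_{e\in E_v}f\gamma_e$ in $\cD$, so for the restriction of $y\in N$ this sum is $\langle y,f\rangle=0$. The sum is continuous in $y$, by regularity and Cauchy--Schwarz.
\end{enumerate}

Let $\psi(\zeta)$ equal $1/\zeta$ near $\omega(f)$, and $0$ near the rest of the spectrum of $A$. By Runge's theorem, $\psi(A)$ is a norm limit of polynomials in $A$. So it preserves $N_v$, by (a). By the choice of $f$,
$$A\psi(A)=\bigoplus_{e\in E_v}\pi_{e,\omega}.$$
Applying (b) to $y=\psi(A)(z|_{E_v})$ gives $\sum_{e\in E_v}z^\omega(e)=0$. This completes the proof of Theorem~\ref{th:structure}.\qed

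\subsection{Two Consequences}

\begin{corollary}\label{cr:real}
Almost surely, $Z(\bar x)=Z(x)$.
\end{corollary}
\begin{proof}
The space $Z(\bar x)$ is the complex conjugate of $Z(x)$, and each $W(X)$ is closed under conjugation.
\end{proof}

\begin{corollary}\label{cr:gap}
Suppose that $Z(x)$ is almost surely a fixed subspace $Z\ne0$. Then there is a subgroup $S$, with a cofinite marked subtree $X$, such that
$$0<\dim_SW(X)\le\dim_GZ.$$
Each mark $v$ of $X$ has $S_v=G_v$, and either $G_v$ is infinite or $v$ is marked in some $L_\ell$. If $L$ has the standard marking, then $\dim_GZ\ge\delta$.
\end{corollary}
\begin{proof}
The family in Theorem~\ref{th:structure} is now non-random, and $G$ permutes it. By (2), some member $X$ has $W(X)\ne0$. Let $S$ be its stabilizer. By (1) and the finiteness of $G\bs E$, $X$ is cofinite for $S$. By (2), $\dim_SW(X)\le\dim_GZ$. The statement on marks follows from (3).

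If $L$ has the standard marking, then each mark of $X$ has infinite $S_v$. So $X$ has the standard marking too, and $\dim_SW(X)=\rho(S)\ge\delta$.
\end{proof}

\section{Variability of Power Kernels}\label{se:vary}

In this section we show that the span of a generic power kernel is not random, and we bound its dimension from above.

For $\ell\in\cL$ and $1\le j\le m$, let $\xi_{\ell,j}$ be uniform on the unit circle and $s_{\ell,j}$ uniform on $\{0,1\}$, all independent. Products of families are taken entrywise. The family
$$\xi\tau^s=\xi+(\tau-1)\xi s$$
is an affine function of $\tau\in\C$. If $|\tau|=1$, it has the same law as $\xi$ and is independent of $s$.

\begin{theorem}\label{th:nonrandom}
There is a $G$-invariant subspace $Z$ with $Z(\xi)=Z$ almost surely.
\end{theorem}
\begin{proof}
Put $x=\xi\tau^s$ and $x'=\bar\xi\tau^s$. We claim that the dimensions of $Z(x)$, of $Z(x')$, and of their closed sum are each constant for $\tau$ outside a countable set.

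Take further independent uniform signs $y^k_\ell=\pm1$, for $k\ge1$, and put $\Phi_{y^k}z=\sum_\ell y^k_\ell z_\ell$. By the law of large numbers, $r^{-1}\sum_{k\le r}y^k_\ell\,\Phi_{y^k}z\to z_\ell$ for each $z$ in a countable dense subset of $N(x)$. So $Z(x)$ is the closure of $\sum_k\Phi_{y^k}N(x)$.

The closure of the sum of the first $r$ terms has dimension $r\dim_G\ker\Phi_x-\dim_G\ker\Psi$, where
$$
\Psi(z^1,\dots,z^r)=\Bigl(\Phi_xz^1,\dots,\Phi_xz^r,\ \sum_k\Phi_{y^k}z^k\Bigr).
$$
Both $\Phi_x$ and $\Psi$ are affine in $\tau$. So Lemma~\ref{lm:pencil}, applied for every $r$, proves the claim for $Z(x)$. The same argument treats $Z(x')$ and, with $2r$ blocks, the sum.

For real $\tau$ we have $x'=\bar x$, so the three dimensions agree by Corollary~\ref{cr:real}. Hence they agree for all but countably many complex $\tau$, and for these $Z(x)=Z(x')$ almost surely.

Choose such a $\tau$ on the unit circle that is not a root of unity. Then $x'$ is the conjugate of $\xi\tau^{-s}$. So Corollary~\ref{cr:real} gives $Z(\xi\tau^s)=Z(\xi\tau^{-s})$. Changing variables, $Z(\xi\tau^{2s})=Z(\xi)$ almost surely.

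Let $F(\xi)$ be a matrix entry of the projection onto $Z(\xi)$. Then $F(\xi)=\Ex_sF(\xi\tau^{2s})$. This averaging multiplies the Fourier coefficient of $\prod\xi_{\ell,j}^{k_{\ell,j}}$ by $\prod(1+\tau^{2k_{\ell,j}})/2$. That factor has modulus less than $1$ unless all $k_{\ell,j}$ vanish. So $F$ is constant.
\end{proof}

The next proof adapts a classical fact: in a linear space of matrices, every member maps the kernel of a member of maximal rank into the image of that member (see \cite{Fl62}).

\begin{theorem}\label{th:upper}
The space $Z$ of Theorem~\ref{th:nonrandom} satisfies
$$m\dim_GZ\le n\dim_H\bigl(W(L)\cap Z\bigr).$$
\end{theorem}
\begin{proof}
Restrict all the operators $\Phi$ to the non-random space $\cW'=\bigoplus_\ell(W(L_\ell)\cap Z)$, which contains $N=N(\xi)$. Let $P=P_N$, and let $R$ be the closure of $\Phi_\xi\cW'$. For $|\tau|=1$ and $\tau\ne1$, the operator
$$
\Phi_{\xi\tau^s}\bigl(1-P+(\tau-1)^{-1}P\bigr)=\Phi_\xi+\Phi_{\xi s}P+(\tau-1)\Phi_{\xi s}(1-P)
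$$
has the same rank as $\Phi_{\xi\tau^s}$, namely $\dim_GR$. Letting $\tau\to1$, we see that $\Phi_\xi+\Phi_{\xi s}P$ has rank at most $\dim_GR$. Its image is $\Phi_\xi\cW'+\Phi_{\xi s}N$. Hence $\Phi_{\xi s}N\subset R$ almost surely.

Flipping one bit $s_{\ell,j}$ preserves the measure and changes neither $N$ nor $R$. It changes $\Phi_{\xi s}z$ by $\pm\xi_{\ell,j}z_\ell$ in the $j$-th coordinate. Therefore $Z^m\subset R$, and $m\dim_GZ\le\dim_G\cW'$.
\end{proof}

\section{Proofs of the Main Results}\label{se:proof}

In this section we prove the results of Sections 1 and~\ref{se:main}.

Assume the hypotheses of Theorem~\ref{th:main}. Let $L,Y$ be cofinite subtrees for $H,K$, with their standard markings. Since $c>0$, both $W(L)$ and $W(Y)$ are nonzero.

Each $g_iL$ meets $Y$, by Subsection~\ref{sb:flows}. Consider the graph on $J/H\amalg J/K$ that joins $jK$ to $jg_iH$, for all $j\in J$ and all $i$. It is connected, since $g_1=1$ and $H,K$ and the $g_i$ generate $J$. So the $J$-translates of $L$ and $Y$ form a subtree, cofinite for $J$. We replace $G$ by $J$ and $T$ by this subtree, keeping the original $\delta$. Now $G\bs E$ is finite and $\dim_GW(T)=\rho(J)$.

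\begin{lemma}\label{lm:join}
The translates of $W(L)$ and $W(Y)$ span a dense subspace of $W(T)$.
\end{lemma}
\begin{proof}
Let $\mathcal F\subset\cD$ be the annihilator of these translates. We must show that $\mathcal F$ annihilates $W(T)$.

Let $X$ be a translate of $L$ or $Y$. A \emph{source} at $v\in V_X$ is a $\phi\in\ell^2(E_X)$ with $\dv\phi=-\one_v$ at all unmarked vertices. Sources exist: if $w\in W(X)$ and $w(e)=1$, then $C_ew$ is a source at $he$. The difference of sources at $v$ and $v'$ is the unit flow along the path from $v$ to $v'$, plus an element of $W(X)$. So for $f\in\mathcal F$ the number
$$c_X(f)=f(v)+\langle\phi,f\rangle$$
is independent of $v$ and $\phi$. By Lemma~\ref{lm:domain}, a dense set of $f\in\mathcal F$ satisfies
$$\sum_X\sum_{e\in E_X}|f(te)-c_X(f)|^2<\infty,$$
and hence the same with $he$ in place of $te$.

Fix such an $f$. As $K\cap g_iHg_i^{-1}$ is infinite, $Y$ and $g_iL$ share either infinitely many edges or a vertex of infinite degree in both. Either way $c_Y(f)=c_{g_iL}(f)$, and likewise for the translates of this pair. By the connectedness above, all the $c_X(f)$ equal one constant. Subtracting it from $f$ and applying equation~\eqref{eq:parts} shows that $f$ annihilates $W(T)$.
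\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Let $U$ be the closed span of the translates of $W(L)$. Put
$$a=\delta+\rho(H)-\dim_GU,\qquad b=\dim_K\bigl(W(Y)\cap U\bigr).$$
We have $0<b\le\rho(K)$, since $W(Y\cap g_iL)\subset W(Y)\cap U$.

By Lemma~\ref{lm:join}, the sum map $\bigoplus_{gK}gW(Y)\to W(T)/U$ has dense image. It kills $\bigoplus_{gK}g(W(Y)\cap U)$. Hence $\rho(J)-\dim_GU\le\rho(K)-b$, which is the required bound on $a+b$.

Take any positive integers with $m/n<c/b$. The operator $\Phi_\xi$ maps $\bigoplus_\ell W(Y\cap L_\ell)$, whose $K$-dimension is at least $nc$, into $(W(Y)\cap U)^m$, whose $K$-dimension is $mb$. So it has a nonzero kernel with positive probability, and the space $Z$ of Theorem~\ref{th:nonrandom} is nonzero. By Corollary~\ref{cr:gap},
$$\delta\le\dim_GZ\le\dim_GU,$$
so $a\le\rho(H)$.

The sum map $\bigoplus_{gH}gW(L)\to U$ has a kernel of dimension $a-\delta$. In particular $a\ge\delta$. The same map takes $\bigoplus_{gH}g(W(L)\cap Z)$ into $Z$, so Theorem~\ref{th:upper} gives
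$$a-\delta\ge\dim_H\bigl(W(L)\cap Z\bigr)-\dim_GZ\ge(m/n-1)\dim_GZ.$$
Whether or not $m>n$, it follows that $a\ge\delta m/n$. Letting $m/n\to c/b$ gives $ab\ge\delta c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:optimal}]
Only finitely many terms of the sum are positive, and we may assume that one is. Conjugating $H$, we may assume that the term $g=1$ is positive. Apply Theorem~\ref{th:main} to the positive terms. In the case of equality we get $a=\rho(H)$ and $b=\rho(K)$, so $\rho(J)\le\delta$. Also $\rho(J)>0$, since $W(T)\ne0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cr:Soroko}]
Here $\delta=1$. We may assume $\rr(H\cap K)>0$. Theorem~\ref{th:main} with $r=1$ gives $\rr(H\cap K)\le ab$, where $a+b\le i$ and $a\le\rr(H)$. Maximize $ab$, and use the fact that $\rr(H\cap K)$ is an integer. If $\rr(H\cap K)=\rr(H)\rr(K)$, then $a=\rr(H)$ and $b=\rr(K)$, so $\rho(J)\le1$.
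\end{proof}

\begin{proof}[Proof of Corollary~\ref{cr:DI}]
Use the Bass--Serre tree, whose edge stabilizers are trivial. It suffices to bound a finite sum of positive terms, so we may pass to a countable subgroup of $G$.

By the Kurosh decomposition, a tame $S$ has $-\chi(S)=\sum_j\alpha_j-1$. Here a free generator contributes $\alpha_j=1$, and a factor $S_j$ contributes $\alpha_j=1-1/|S_j|$. Each $\alpha_j$ lies in $[1-1/q,1]$ or, only if $\beta=2$, equals $1/2$. A positive value of $-\chi(S)$ needs at least two terms, and at least three if all equal $1/2$. So it is at least $1-2/q$ if $\beta=1$, and at least $1/2-1/q$ if $\beta=2$. Thus $\delta\ge1/(\beta\theta)$, and Theorem~\ref{th:optimal} settles the factor-free case.

For Kurosh rank, pass to $J$ and its subtree as before. Mark the vertices of $L$ and $Y$ that have nontrivial stabilizer in $H$ and $K$, respectively. By Lemma~\ref{lm:euler}, $W(L)$ and $W(Y)$ have dimensions $\kr(H)$ and $\kr(K)$, and $W(Y\cap gL)$ has dimension at least $\kr(K\cap gHg^{-1})$.

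Let $c$ be the sum to be bounded, and let $m/n<c/\kr(K)$. As before, $Z\ne0$. Corollary~\ref{cr:gap} and Theorem~\ref{th:upper} give $S$ and $X$ with
$$0<\dim_SW(X)\le(n/m)\,\kr(H),$$
where each mark of $X$ has nontrivial stabilizer in $S$. It remains to show that $\dim_SW(X)\ge1/(\beta\theta)$.

If $\rho(S)>0$, this follows from Lemma~\ref{lm:euler}. Otherwise that lemma shows that some mark has finite stabilizer. The group $S$ is infinite, since otherwise $X$ would be a finite tree with one mark, and $W(X)$ would be zero. So $\chi(S)=0$, and some $\alpha_j$ is less than $1$. This forces $S=C_2*C_2$. Then $\beta=2$ and $\dim_SW(X)\ge1/2$.
\end{proof}

\section{Concluding Remarks}\label{se:end}

Theorem~\ref{th:optimal} is optimal for every action, and Corollary~\ref{cr:Soroko} is optimal for all values of the ranks. For a general action we do not claim that the bound of Theorem~\ref{th:main} is attained for all values of $\rho(H)$, $\rho(K)$ and $\rho(J)$.

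A remark in Section~4 of the arXiv version of \cite{Iv18} cites examples with equality in equation~\eqref{eq:shnc} whose generalized join has arbitrarily large rank. Read literally, this is incompatible with Theorem~\ref{th:main}; we have not examined those examples. Partly for this reason, we finish with a second, independent proof of Theorem~\ref{th:main} for free groups acting freely. It counts leading terms, in the spirit of Mineyev's proof and its simplification by Dicks \cite{Di11}.

Let $J$ act on its Cayley tree, and fix a bi-invariant order on $J$. For $S\le J$, let $D_S$ be the Malcev--Neumann division ring of formal series over $S$ with rational coefficients and well-ordered support.

Let $S\ne1$ be finitely generated, and take a cofinite subtree for $S$. Let $\cW_S$ be the space of rational-valued, divergence-free functions on its edges whose support is well ordered in each $J$-orbit of edges. This is $H_1(S;D_S)$, a left $D_S$-space of dimension $\rr(S)$. Using the subtrees $L$, $Y$ and $Y\cap g_iL$, we have
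$$\cW_{K\cap g_iHg_i^{-1}}\subset\cW_K\cap g_i\cW_H\subset\cW_J.$$

The spaces $\cW_H$ and $\cW_K$ span $\cW_J$ over $D_J$. To see this, take a class in the dual space $H^1(J;D_J)$ that vanishes on $H$ and $K$. It gives an affine action of $J$ on $D_J$ in which $H$ and $K$ fix points $p$ and $p'$. Every nontrivial element has exactly one fixed point, so $g_ip=p'$ for all $i$. As $g_1=1$, the group $J$ fixes $p$, and the class is zero.

Choose a basis of $\cW_J$ from $\cW_H\cup\cW_K$. It defines a flag whose $\rr(J)$ successive quotients are copies of $D_J$. Let $h_j$, $k_j$ and $c_{ij}$ be the dimensions, over their own division rings, of the $j$-th graded pieces of $\cW_H$, $\cW_K$ and $\cW_{K\cap g_iHg_i^{-1}}$. By the choice of basis, $h_j+k_j\ge1$ for all $j$.

The leading elements of a $d$-dimensional left $D_S$-subspace of $D_J$ form exactly $d$ cosets $Sy$. Indeed, choose one such coset. The members of the subspace that vanish on it form a hyperplane, and its leading cosets are the remaining ones. So the statement follows by induction.

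The map $(i,(K\cap g_iHg_i^{-1})y)\mapsto(Hg_i^{-1}y,Ky)$ is injective, because the $g_i$ lie in distinct double cosets. Hence $\sum_ic_{ij}\le h_jk_j$, and $c\le\sum_jh_jk_j$.

Let $a$ be the sum of the $h_j$, and $b$ the largest of the $k_j$, over those $j$ with $h_jk_j>0$. Then $c\le ab$, $a\le\rr(H)$ and $b\le\rr(K)$. Finally,
$$a+b-1\le\sum_j(h_j+k_j-1)=\rr(H)+\rr(K)-\rr(J),$$
as required.

\end{document}
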